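\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[norelsize,ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\rew}{\mathrm{rew}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\nuh}{\widehat{\nu}}
\newcommand{\Build}{\texttt{Build}}
\newcommand{\BallCover}{\texttt{BallCover}}
\newcommand{\TrackCover}{\texttt{TrackCover}}
\newcommand{\Refine}{\texttt{Refine}}
\newcommand{\Trial}{\texttt{Trial}}

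\title{Hitting Time Oracles in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an almost-linear time algorithm that preprocesses an irreducible Markov chain so that the expected hitting time between any two states can be $(1\pm\ep)$-approximated in subpolynomial time. The chain need not be reversible. It suffices that $1/\ep$ and the logarithm of the largest hitting time are subpolynomial. With polynomial preprocessing time, we obtain near-linear size and polylogarithmic query time. Data structures of this kind were known for commute times (Spielman--Srivastava '08, Cohen--Kelner--Peebles--Peng--Sidford--Vladu '16). For hitting times, to our knowledge, the best methods were to invert a matrix or to solve one linear system per target, even on undirected graphs.

The main difficulty is that a hitting time can be much smaller than the corresponding commute time while being determined by a rare event. We exploit the fact that the states that can be reached quickly from a common source are approximately linearly ordered. Along such an order, the contributions of rare events are monotone and can be computed together.
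\end{abstract}

\section{Introduction}

Hitting times are among the most basic statistics of a Markov chain, and they are widely used as a directed notion of distance in networks. For states $u$ and $v$, let $H(u,v)$ be the expected number of steps that the chain started at $u$ takes to reach $v$. We study how quickly all of these numbers can be approximated.

\begin{definition}[Hitting time oracles]
An \emph{$\ep$-hitting time oracle} for a Markov chain is a data structure that, given any two states $u$ and $v$, returns a number $\Ht(u,v)$ with
$$(1-\ep)H(u,v)\le \Ht(u,v)\le (1+\ep)H(u,v).$$
\end{definition}

The analogous problem for the \emph{commute time} $C(u,v):=H(u,v)+H(v,u)$ is well understood. Spielman and Srivastava \cite{SS08} sketch all commute times of an undirected graph in near-linear time, and \cite{CKP16,CKK18} extend this to directed graphs. These sketches do not determine the two summands. For example, if $u$ is a leaf with neighbor $v$ in an unweighted graph with $m$ edges, then $H(u,v)=1$ while $C(u,v)=2m$.

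One linear system gives the hitting times to one fixed target. For a chain with $n$ states and $m$ transitions, this yields an oracle of size $n^2$ in $\Ot(mn)$ time \cite{CKK18}, and matrix inversion yields one in $n^{\omega+o(1)}$ time. The gap between the two problems has been noted repeatedly. Sarkar and Moore \cite{SM07} point out that even the hitting times from one fixed source seem hard to compute. Zhao et al.\ \cite{ZCD13} study heuristic embeddings. Velingker et al.\ \cite{VSK22} remark that it is unclear how to handle hitting times as efficiently as commute times, and they obtain additive estimates for undirected graphs. Fast algorithms are known for stationary averages of hitting times in undirected graphs \cite{ZXZ20}, for single pairs \cite{HSDT25}, and for single targets with entrywise accuracy \cite{GNY25}. Recent dynamic algorithms for random-walk quantities apply to expanders and to a restricted class of directed graphs \cite{PSYZ26}.

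It is not clear that a small oracle should exist at all. Hitting times form a directed metric, and approximating the shortest path metric of a dense directed graph to any finite factor requires $\Omega(n^2)$ bits, since it determines reachability.

\subsection{Our Results}

Throughout, we consider an irreducible Markov chain with $n$ states and $m$ nonzero transition probabilities. We are also given a number $W\ge\max\{4,m,1+\max_{u,v}H(u,v)\}$, and we let $\lambda:=\lceil\log_2W\rceil$. For random walks on undirected or Eulerian graphs with polynomially bounded weights, $\lambda=O(\log n)$. For general chains, the solvers of \cite{CKP16,CKK18} also depend polylogarithmically on a condition number of this kind.

\begin{theorem}\label{thm:main}
Consider an irreducible Markov chain, $\ep\in(0,1)$, and an integer $k\ge1$. With high probability, an $\ep$-hitting time oracle with size $nm^{1/k}(\lambda/\ep)^{O(k)}$ and query time $(\lambda/\ep)^{O(k)}$ can be constructed in time $m^{1+1/k}(\lambda/\ep)^{O(k)}$.
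\end{theorem}

For constant $k$, the query time is $\poly(\lambda/\ep)$. Taking $k=\lceil\sqrt{\log m/\log(\lambda/\ep)}\rceil$ gives the following:

\begin{corollary}\label{cor:pairs}
If $\lambda/\ep\le n^{o(1)}$, then an $\ep$-hitting time oracle with size $n^{1+o(1)}$ and query time $n^{o(1)}$ can be constructed in $m^{1+o(1)}$ time. In particular, the hitting times of any $p$ pairs can be $(1\pm\ep)$-approximated in $(m+p)n^{o(1)}$ time, and those of all pairs in $n^{2+o(1)}$ time.
\end{corollary}

The exponents in Corollary \ref{cor:pairs} are optimal. If we allow a slower construction, the size and the query time become optimal up to $\poly(\lambda/\ep)$ factors:

\begin{theorem}\label{thm:small}
Every irreducible Markov chain has an $\ep$-hitting time oracle with size $n\cdot\poly(\lambda/\ep)$ and query time $\poly(\lambda/\ep)$. With high probability, it can be constructed in $\poly(n,\lambda/\ep)$ time.
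\end{theorem}

We leave open whether the construction time in Theorem \ref{thm:small} can be lowered to $m\cdot\poly(\lambda/\ep)$. One ingredient of both theorems does achieve this bound:

\begin{lemma}\label{lem:near}
For $\gamma\in(0,1)$, there is an $m\cdot\poly(\lambda/\gamma)$-time algorithm that builds a data structure $H^0$ with size $n\cdot\poly(\lambda/\gamma)$ and query time $\poly(\lambda/\gamma)$ such that, with high probability,
$$|H^0(u,v)-H(u,v)|\le\gamma\, C(u,v)\qquad\text{for all }u,v.$$
\end{lemma}

Finally, we apply Theorem \ref{thm:main} to escape probabilities. The pairs for which the probability below is zero are the ones described by the dominator tree of $o$ in the reversed graph, so this result is a quantitative analogue of a dominator tree.

\begin{corollary}\label{cor:escape}
Fix a state $o$ and a constant $c$. Within the bounds of Theorem \ref{thm:main}, one can build a data structure that, given $u$ and $v\ne o$, returns the probability that the chain started at $u$ reaches $o$ before $v$, up to relative error $\ep$ plus additive error $W^{-c}$.
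\end{corollary}

\subsection{Technical Overview}

Lemma \ref{lem:near} follows the approach of \cite{SS08}: write the desired quantity in terms of inner products, reduce the dimension, and compute the sketch with a linear system solver. It leaves the pairs with $H(u,v)\ll C(u,v)$. For such a pair, $H(u,v)$ can be dominated by a rare event in which the walk slips past $v$ and needs a long time to come back.

To handle these pairs, we use the following property of Markov chains. If $H(u,x)\le r$ and $H(u,y)\le r$, then $H(x,y)\le2r$ or $H(y,x)\le2r$. As a result, the states that $u$ reaches quickly can be arranged in a sequence $v_1,\ldots,v_N$ in which all forward hitting times are small. We call such a sequence a \emph{track}. For every state $x$, the function $t\mapsto H(x,v_t)$ is nonincreasing up to a small additive error.

We build the oracle in rounds, each of which halves the additive error while barely increasing the relative error. A round starts by partitioning the targets into tracks. Only the sources in a \emph{basin} around a track need better estimates, and we arrange for the basins to overlap little. To estimate $H(u,v_t)$, we split the walk from $u$ into $O(\lambda)$ \emph{jumps}, each of which runs until the walk exits some region. Precomputed exit distributions have also been used to shortcut walks for spanning tree generation \cite{KM09}. Here, a jump typically ends in one of two ways:
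\begin{enumerate}
\item[(a)] It ends at a state from which $v_t$ takes a long time to reach. The previous round already has small relative error on such states. Their total contribution can be made monotone in $t$, so we can compute it for all sources and all $t$ by divide-and-conquer.
\item[(b)] It ends on the track, at a state from which $v_t$ is reached quickly. These states have bounded values, so a sparse sample of the exit distribution represents them well.
\end{enumerate}
After the last jump, the walk is close to $v_t$ in commute time and Lemma \ref{lem:near} applies.

It remains to keep the regions small. A walk that moves along a track can fall far back, and the region for its jump must then include the states that it falls to. We show that no state is needed by many jumps, because each such jump decreases the rate of passages from a fixed set to the current point of the track by a definite factor.

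\section{Preliminaries}

\subsection{Markov chains and hitting times}

Let $V$ be the state space, $P$ the transition matrix, $\pi$ the stationary distribution, and $\xi_0,\xi_1,\ldots$ the walk. For a set or state $A$, let $\tau_A$ be the first time $i\ge0$ with $\xi_i\in A$, and let $\tau_v^+$ be the first positive time at $v$. Thus $H(u,v)=\E_u\tau_v$. The function $H$ satisfies the triangle inequality, and $H(u,v)\ge1$ for $u\ne v$. We use the standard identities \cite[Chapter 2]{AF02}
\begin{equation}\label{eq:kac}
\pi_v\E_v\tau_v^+=1,\qquad \pi_v\Pr\nolimits_v[\tau_u<\tau_v^+]=1/C(u,v)\quad(u\ne v).
\end{equation}
In particular, $\pi_v\ge1/W$. By the strong Markov property, if $H(x,v)\ge M>0$ for all $x\in A$, then
\begin{equation}\label{eq:markov}
\Pr\nolimits_u[\tau_A<\tau_v]\le H(u,v)/M.
\end{equation}

The degree of a state is its in-degree plus its out-degree in the transition graph, and $\vol(A)$ is the sum of the degrees in $A$. Thus $\vol(V)=2m$. Define the \emph{in-ball}
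$$\In(v,r):=\{x: H(x,v)\le r\}.$$
Every $x\ne v$ has an out-neighbor $y$ with $H(y,v)\le H(x,v)-1$. Therefore, every state of $\In(v,r)$ has a path to $v$ inside $\In(v,r)$.

\subsection{Exit distributions and solvers}

For $R\subsetneq V$, let $\nu_u^R$ be the distribution of the first state outside $R$ on the walk from $u$, and let $T_R(u):=\E_u\tau_{V\setminus R}$. We write $\nu[f]$ for the expectation of $f$ under $\nu$. If $v\notin R$, then
\begin{equation}\label{eq:exit}
H(u,v)=T_R(u)+\nu_u^R[H(\cdot,v)].
\end{equation}

As in \cite{CKK18}, we count exact arithmetic operations, and we measure size in words. The notation $\Ot$ hides $\poly(\lambda)$ factors. ``With high probability'' means with probability $1-W^{-c}$ for any desired constant $c$. We take union bounds over $W^{O(1)}$ such events without further comment.

We may assume that $(\lambda/\ep)^k\le W$, with $k=1$ in Theorem \ref{thm:small}, and similarly that $\lambda/\gamma\le W^{O(1)}$ in Lemma \ref{lem:near}. Otherwise, computing and storing the entire matrix $H$ meets the claimed bounds. Hence $k\le\lambda$, $\ep\ge1/W$, and all parameters below lie between $W^{-O(1)}$ and $W^{O(1)}$.

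\begin{lemma}[Diagonally dominant solver \cite{CKP16,CKK18}]\label{lem:solve}
Let $A$ be $I-P_{R,R}$ for some $R\subsetneq V$, or $(1+s)I-P$ for some $W^{-O(1)}\le s\le W^{O(1)}$, or the transpose of one of these. Given $b$ with $\|b\|_\infty\le W^{O(1)}$ and a constant $c$, one can compute $A^{-1}b$ up to entrywise error $W^{-c}$ with high probability. The runtime is $\Ot(\vol(R))$ in the first case and $\Ot(m)$ in the second.
\end{lemma}

The cited solver applies because $A$ is row or column diagonally dominant and both $A$ and $A^{-1}$ have norm $W^{O(1)}$. (The rows of $(I-P_{R,R})^{-1}$ sum to $T_R\le W$.) One call computes $T_R(u)$, or $\nu^R_u[f]$ for a given $f$, for all $u\in R$ at once. One transposed call computes $\pi$.

We also use the inner product form of the Johnson--Lindenstrauss lemma:

\begin{lemma}[\cite{JL84,A03}]\label{lem:jl}
Let $Q$ be a $d\times n$ matrix with independent uniform $\pm1/\sqrt d$ entries, for a suitable $d=O(\lambda/\gamma^2)$. For fixed $a,b\in\mathbb R^n$, with high probability $|\langle Qa,Qb\rangle-\langle a,b\rangle|\le\gamma\|a\|\|b\|$.
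\end{lemma}

\section{Reduction to tracks}

In this section, we prove Theorem \ref{thm:main} from two lemmas. We use the following intermediate notion of accuracy.

\begin{definition}
A \emph{$(\theta,\eta)$-oracle} is a function $\Ht:V\times V\to[0,W]$ such that $|\Ht(u,v)-H(u,v)|\le\theta H(u,v)+\eta$ for all $u,v$.
\end{definition}

\begin{definition}[Tracks and basins]
A \emph{$\mu$-track} is a sequence $X=(v_1,\ldots,v_N)$ of distinct states with $H(v_s,v_t)\le\mu$ for all $s\le t$. A \emph{$\delta$-basin} for this $\mu$-track is a set $U$ that contains $\In(v,\mu/\delta)$ for every $v\in X$.
\end{definition}

The first lemma partitions the targets.

\begin{lemma}\label{lem:cover}
Consider a $(\theta,\eta)$-oracle with $\theta\le1/(100\lambda)$, and let $\delta\in(0,1)$ and $\Lambda:=32(336\lambda/\delta)^{k-1}$. There is an algorithm $\TrackCover$ that outputs triples $(X,\mu,U)$ with the following guarantees with high probability:
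\begin{itemize}
\item (Partition) The sequences $X$ partition $V$.
\item (Tracks) Each $X$ is a $\mu$-track with $\delta$-basin $U$, and $\eta\le\mu\le\Lambda\eta$.
\item (Overlap) Each state belongs to $U$ for $\Ot(m^{1/k})$ of the triples.
\item (Runtime) The algorithm uses $\Ot(m^{1+1/k})$ operations and oracle calls.
\end{itemize}
\end{lemma}

The second lemma improves the estimates for the targets on one track.

\begin{lemma}\label{lem:refine}
Consider a $(\theta,\eta)$-oracle and a $\mu$-track $X$ with $\delta$-basin $U$, where $\theta,\delta\le1/10$ and $\eta\le\mu\le\Lambda\eta$. Suppose that $H^0$ from Lemma \ref{lem:near} is available with a sufficiently small accuracy parameter $1/\poly(\lambda\Lambda/\delta)$. There is an algorithm $\Refine$ that computes a record of size $\poly(\lambda\Lambda/\delta)$ for each state in $U$, with the following guarantees with high probability for all $u\in U$ and $v\in X$:
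\begin{itemize}
\item (Queries) The query $(u,v)$ takes $\poly(\lambda\Lambda/\delta)$ time. It reads only $H^0$, the record of $u$, and records of states in $X$.
\item (Approximation) The query returns either a number within $(\theta+5\delta)H(u,v)+\eta/2$ of $H(u,v)$ or the symbol \textsf{far}. It returns \textsf{far} only if $H(u,v)\ge\mu/\delta$.
\item (Runtime) The algorithm uses $\vol(U)\cdot\poly(\lambda\Lambda/\delta)$ operations and oracle calls.
\end{itemize}
\end{lemma}

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{$\Build(P,W,\ep,k)$}
\KwOut{An $\ep$-hitting time oracle}
$\delta\gets\ep/(1500\lambda^2)$, \ $\theta\gets0$, \ $\eta\gets W$, \ $\Ht\gets$ the zero function\;
Build $H^0$ with the accuracy required by Lemma \ref{lem:refine}\;
\For{$2\lambda+1$ rounds}{
Run $\TrackCover$ with $\Ht$, and run $\Refine$ on each resulting triple\;
Define a new $\Ht(u,v)$ as follows. Let $(X,\mu,U)$ be the triple with $v\in X$. If $u\in U$ and the query $(u,v)$ returns a number, truncate that number to $[0,W]$ and use it. Otherwise, use the previous $\Ht(u,v)$\;
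$\theta\gets\theta+5\delta$, \ $\eta\gets\eta/2$\;
}
\Return{$\Ht$, with $\Ht(v,v):=0$}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Approximation.} We show that $\Ht$ is a $(\theta,\eta)$-oracle before each round and at the end. This holds initially. We always have $\theta\le15\delta\lambda=\ep/(100\lambda)$, so both lemmas apply. If a round uses a number returned by $\Refine$, the new bound follows from Lemma \ref{lem:refine}. Otherwise $H(u,v)\ge\mu/\delta\ge\eta/\delta$, so the previous estimate has error at most $(\theta+\delta)H(u,v)$. At the end, $\eta\le1/(2W)\le\ep/2$. Since $H(u,v)\ge1$ for $u\ne v$, the final error is at most $\ep H(u,v)$.

\textbf{Query time.} We have $\lambda\Lambda/\delta=(\lambda/\ep)^{O(k)}$. Each round's oracle calls the previous one at most once, so the query times of the rounds add up to $(\lambda/\ep)^{O(k)}$.

\textbf{Size and runtime.} By ``Overlap,'' the basins of a round have total size $\Ot(nm^{1/k})$ and total volume $\Ot(m^{1+1/k})$. The claimed bounds follow from Lemmas \ref{lem:near}, \ref{lem:cover}, and \ref{lem:refine}.
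\end{proof}

\section{Covering the states by tracks}

We now prove Lemma \ref{lem:cover}. The property of Markov chains that we rely on is the following.

\begin{proposition}\label{prop:compare}
Let $Y$ be a set of $q\ge2$ states with $H(u,y)\le r$ for all $y\in Y$. Then there are distinct $y,y'\in Y$ with $H(y,y')\le rq/(q-1)$.
\end{proposition}

\begin{proof}
Some $y'\in Y$ is the first state of $Y$ on the walk from $u$ with probability at most $1/q$. Applying (\ref{eq:exit}) to $V\setminus Y$ gives $r\ge H(u,y')\ge(1-1/q)\min_{y\in Y\setminus\{y'\}}H(y,y')$.
\end{proof}

With $q=2$, this defines a tournament on the states that $u$ reaches quickly. We turn a tournament into a track by running randomized quicksort on it, as in \cite{ACN08}.

\begin{proposition}\label{prop:sort}
Consider a tournament on $X\subseteq V$ in which $x\to y$ implies $H(x,y)\le r$. Quicksort arranges $X$ into a $2r$-track, using $\Ot(|X|)$ comparisons with high probability.
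\end{proposition}

\begin{proof}
A random pivot $p$ is placed after the states $x$ with $x\to p$ and before all others. If $x$ ends up before $y$, then the pivot that separated them has $H(x,p)\le r$ and $H(p,y)\le r$. In any tournament, at most $2d+1$ vertices have out-degree at most $d$, and the same holds for in-degrees. Therefore, each pivot leaves at most a $7/8$ fraction on either side with constant probability, and the recursion depth is $O(\lambda)$ with high probability.
\end{proof}

\subsection{Covering in-balls}

We start by covering small in-balls with slightly larger ones that overlap little. The algorithm repeatedly samples centers among the states that are not yet covered, in the spirit of \cite{TZ01}.

\begin{proposition}\label{prop:balls}
Given $Y\subseteq V$, $\rho\ge2\eta$, and the oracle of Lemma \ref{lem:cover}, $\BallCover(Y,\rho)$ outputs centers $c\in Y$, sets $U_c$, and an assignment of $Y$ to the centers. With high probability,
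\begin{itemize}
\item (Containment) $U_c\subseteq\In(c,21\lambda\rho)$, and $\In(v,\rho)\subseteq U_c$ whenever $v$ is assigned to $c$.
\item (Overlap) Each state lies in $O(\lambda^3)$ of the sets $U_c$.
\item (Runtime) The algorithm uses $\Ot(m)$ operations and oracle calls.
\end{itemize}
\end{proposition}

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{$\BallCover(Y,\rho)$}
\For{$i\gets0,1,\ldots,\lambda$}{
$d_i\gets(20\lambda-10i)\rho$, \ $p_i\gets\min(1,2^i/W)$\;
Make each unassigned state of $Y$ a center independently with probability $p_i$\;
\ForEach{new center $c$}{
$U_c\gets$ the states found by a backward search from $c$ that only enters states $x$ with $\Ht(x,c)\le d_i$\;
Assign to $c$ every unassigned $v\in Y\cap U_c$ with $\Ht(v,c)\le d_i-3\rho$\;
}}
\end{algorithm}

\begin{proof}
By the bounds on $\theta$ and $\eta$, for any $0\le d\le20\lambda\rho$ and any pair of states, $H\le d-\rho$ implies $\Ht\le d$, and $\Ht\le d$ implies $H\le d+\rho$. Since in-balls are connected, a center of iteration $i$ satisfies
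$$\In(c,d_i-\rho)\subseteq U_c\subseteq\In(c,d_i+\rho).$$
In addition, every $v\in Y$ with $H(v,c)\le d_i-4\rho$ is assigned by the end of the iteration. Since $p_\lambda=1$, all of $Y$ is eventually assigned.

\textbf{Containment.} If $v$ is assigned to $c$, then $H(v,c)\le d_i-2\rho$. By the triangle inequality, $\In(v,\rho)\subseteq\In(c,d_i-\rho)$.

\textbf{Overlap.} Iteration $0$ has $O(\lambda)$ centers with high probability. Now fix $i<\lambda$, and write $v\Rightarrow y$ if $H(v,y)\le d_i-4\rho$. With high probability, every state $v$ that is still unassigned after iteration $i$ has $v\Rightarrow y$ for at most $D=O(\lambda/p_i)$ states $y$ that were unassigned before it. Otherwise, one of these states would have become a center.

Fix $u$. Let $Y'$ be the set of states $y\in Y$ that are unassigned after iteration $i$ and have $H(u,y)\le d_{i+1}+\rho=d_i-9\rho$. The undirected graph of the relation $\Rightarrow$ on $Y'$ has average degree at most $2D$, so it has an independent set of size at least $|Y'|/(2D+1)$. On the other hand, it has no independent set of size $4\lambda+1$, by Proposition \ref{prop:compare} and
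$$(d_i-9\rho)\left(1+\frac1{4\lambda}\right)\le d_i-4\rho.$$
Hence $|Y'|=O(\lambda^2/p_i)$. A center $c$ of iteration $i+1$ can have $u\in U_c$ only if $c\in Y'$. Since $p_{i+1}\le2p_i$, there are $O(\lambda^2)$ such centers with high probability.

\textbf{Runtime.} The search from $c$ costs $O(\vol(U_c))$, so the bound follows from ``Overlap.''
\end{proof}

\subsection{The algorithm and proof of Lemma \ref{lem:cover}}

We sample hubs in each set $U_c$. The targets that are reached quickly from one hub form a track. Every other target has an in-ball of small volume, and we retry it with a smaller radius.

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{$\TrackCover$}
$\kappa\gets(2m)^{1/k}$, \ $r_i\gets2\eta(336\lambda/\delta)^{k-i}$ for $0\le i\le k$, \ $Y\gets V$\;
\For{$i\gets0,1,\ldots,k-1$}{
Run $\BallCover(Y,r_i/(21\lambda))$\;
\ForEach{center $c$}{
Sample $\Theta(\kappa\lambda)$ hubs from $U_c$, with probabilities proportional to degree\;
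For each $v$ assigned to $c$, if some hub $z$ has $\Ht(z,v)\le2r_{i+1}$, attach $v$ to one such hub and remove $v$ from $Y$\;
\ForEach{hub with a nonempty set $X$ of attached states}{
Sort $X$, orienting each pair in the direction with smaller $\Ht$\;
Output $(X,16r_{i+1},U_c)$\;
}}}
\end{algorithm}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
Note that $r_i/(21\lambda)=16r_{i+1}/\delta\ge2\eta$, so Proposition \ref{prop:balls} applies.

\textbf{Partition.} We show that, before iteration $i$, every $v\in Y$ has $\vol(\In(v,r_i))\le2m/\kappa^i$. This is trivial for $i=0$. If it holds for $i$, then $\vol(U_c)\le2m/\kappa^i$ for every center, because $U_c\subseteq\In(c,r_i)$. Suppose that $v$ is assigned to $c$ and that $\vol(\In(v,r_{i+1}))>2m/\kappa^{i+1}$. This in-ball is contained in $U_c$ and has at least a $1/\kappa$ fraction of its volume. With high probability it contains a hub $z$. Then $\Ht(z,v)\le2r_{i+1}$, so $v$ is removed. This completes the induction. For $i=k$ the volume bound is $1$, which no in-ball satisfies. Hence $Y$ ends up empty.

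\textbf{Tracks.} Write $r=r_{i+1}\ge2\eta$. Each state $v$ attached to $z$ has $H(z,v)\le3r$. By Proposition \ref{prop:compare}, any two such states have hitting time at most $6r$ in some direction. The smaller of their two estimates is at most $7r$, so the hitting time in the chosen direction is at most $8r$. By Proposition \ref{prop:sort}, $X$ is a $\mu$-track with $\mu=16r\in[\eta,\Lambda\eta]$. By ``Containment,'' $U_c$ contains $\In(v,\mu/\delta)$ for all $v\in X$.

\textbf{Overlap and runtime.} Each state lies in $O(k\lambda^3)$ sets $U_c$, and each of them is output $O(\kappa\lambda)$ times. In each iteration, each target is compared with $O(\kappa\lambda)$ hubs.
\end{proof}

\section{Refining the estimates on a track}\label{sec:refine}

In this section, we prove Lemma \ref{lem:refine}. We use two subroutines for exit distributions, both of which are analyzed in Section \ref{sec:exit}. The first one approximates the expectations of a monotone family of functions with small relative error.

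\begin{lemma}\label{lem:mono}
Consider $R\subsetneq V$, $\delta,\beta\in[W^{-O(1)},1]$, and functions $f_1\ge f_2\ge\cdots\ge f_N$ from $V\setminus R$ to $[0,W]$, where $N\le n$. With $\vol(R)\cdot\poly(\lambda/\delta)$ operations and function evaluations, one can compute a list of $\poly(\lambda/\delta)$ numbers for each $u\in R$. With high probability, for every $t$ this list yields an estimate of $\nu_u^R[f_t]$ with error at most $\delta\nu_u^R[f_t]+\beta$, in $\poly(\lambda/\delta)$ time.
\end{lemma}

The second one sparsifies all exit distributions of a region at once.

\begin{lemma}\label{lem:sparse}
Consider $R\subsetneq V$ and $\gamma\in[W^{-O(1)},1]$. In time $\vol(R)\cdot\poly(\lambda/\gamma)$, one can compute for each $u\in R$ a distribution $\nuh_u$ on $V\setminus R$ with $\poly(\lambda/\gamma)$ atoms. For any fixed $f:V\to[0,1]$, with high probability $|\nuh_u[f]-\nu_u^R[f]|\le\gamma$ for all $u\in R$.
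\end{lemma}

Let $X=(v_1,\ldots,v_N)$, and write $H_t(x):=H(x,v_t)$. For a sufficiently large absolute constant $c_0$, set
$$K:=\frac{c_0\lambda\Lambda}{\delta},\qquad M:=K\mu,\qquad\gamma:=\frac1{K^2},\qquad\Delta:=\frac{24M}{\gamma},\qquad\beta:=\frac{\mu}{K}.$$
Thus $\beta=\gamma M=\mu^2/M$ and $\beta\le\eta/(c_0\lambda)$. We use $H^0$ with accuracy $\gamma^2/100$, so that
\begin{equation}\label{eq:near}
|H^0(x,y)-H(x,y)|\le\beta\qquad\text{whenever }C(x,y)\le4\Delta.
\end{equation}

\subsection{Levels and blocks}

For $s\le t$, we have $H_t(x)\le H_s(x)+\mu$. We make the given estimates exactly monotone by using the binary search method of \cite{SS10}. Arrange $1,\ldots,N$ in a balanced binary search tree. Going down from the root, define $g_t(x)$ by truncating $\Ht(x,v_t)$ to the interval $[g_{t^+}(x),g_{t^-}(x)]$. Here $t^-<t<t^+$ are the nearest ancestors of $t$ on each side, and a missing endpoint is replaced by $0$ or $W$, respectively.

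The value $g_t(x)$ is nonincreasing in $t$ and can be evaluated with $O(\lambda)$ oracle calls. By induction on the depth, $\min_{s\le t}\Ht(x,v_s)\le g_t(x)\le\max_{s\ge t}\Ht(x,v_s)$. Since $\eta\le\mu$, it follows that
\begin{equation}\label{eq:g}
|g_t(x)-H_t(x)|\le\theta H_t(x)+3\mu.
\end{equation}

Define the \emph{level} $\ell(x)$ of $x\in U$ to be the least $t$ with $g_t(x)\le2M$. Let $\ell(x):=\infty$ if there is no such $t$ or if $x\notin U$. Let $A_t:=\{x:\ell(x)\le t\}$.

\begin{proposition}\label{prop:levels}
For every $t$, the following hold:
\begin{enumerate}
\item[(a)] $v_t\in A_t$, and $H_t(x)\le3M$ for all $x\in A_t$.
\item[(b)] $H_t(x)\ge M$ for all $x\in U\setminus A_t$.
\item[(c)] $H_t(x)\ge\mu/\delta$ and $|g_t(x)-H_t(x)|\le(\theta+3\delta)H_t(x)$ for all $x\notin A_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (a) and (b) follow from (\ref{eq:g}), $\theta\le1/10$, and $\mu\le M/10$. The first claim in (c) follows from (b) when $x\in U$, and from the definition of a basin otherwise. The second claim then follows from (\ref{eq:g}).
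\end{proof}

Next, we cut the track into blocks. Let $a_0:=1$, and let $a_{i+1}$ be the least $t>a_i$ with $\Ht(v_t,v_{a_i})\ge2\Delta$. \emph{Block $i$} consists of the states $v_t$ with $a_i\le t<a_{i+1}$, and the last block extends to $v_N$.

\begin{proposition}\label{prop:blocks}
Any two states in the same block have commute time at most $4\Delta$. If $s\le a_i$ and $t\ge a_{i+1}$ for some $i$, then $H(v_t,v_s)\ge\Delta$.
\end{proposition}

\begin{proof}
For $s\le t$ in block $i$, we have $H(v_t,v_{a_i})\le3\Delta$. Hence $C(v_s,v_t)\le\mu+3\Delta+\mu\le4\Delta$. For the second claim,
$$\Delta+2\mu\le H(v_{a_{i+1}},v_{a_i})\le\mu+H(v_t,v_s)+\mu.\qedhere$$
\end{proof}

\subsection{Windows}

A \emph{hop} is a pair of block numbers $(i,j)$ whose length $j-i$ is a power of two that divides $i$. Starting from $i<j^*$ and always taking the longest hop that does not pass $j^*$, one reaches $j^*$ in $O(\lambda)$ hops. For a hop $(i,j)$, let $X_j^+:=\{v_t:t\ge a_j\}$.

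\begin{definition}[Windows]
A \emph{window} for the hop $(i,j)$ is a set $R\subseteq A_{a_j}\setminus X_j^+$ such that $\nu_x^R(A_{a_j}\setminus X_j^+)\le2\gamma$ for every $x$ in block $i$.
\end{definition}

A window must contain block $i$, since that block is a subset of $A_{a_j}\setminus X_j^+$. Say that the hop $(i,j)$ \emph{needs} the level $b\le a_j$ if some $x$ in block $i$ has
$$\Pr\nolimits_x[\tau_{A_b}<\tau_{X_j^+}]>\gamma.$$
The next proposition is the reason that small windows exist.

\begin{proposition}\label{prop:need}
Each level is needed by $O(\lambda^2/\gamma)$ hops.
\end{proposition}

\begin{proof}
Fix a level $b$, let $A:=A_b$, and fix one of the $O(\lambda)$ hop lengths. Among the hops $(i,j)$ of this length that need $b$, at most one has $a_i<b$. Discard it, and keep every second one of the others. Let $x_1,\ldots,x_L$ be states in their starting blocks that witness the need, in track order. It suffices to show that $L=O(\lambda/\gamma)$.

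Suppose that $x_r$ belongs to the hop $(i,j)$. Then $x_{r+1}$ lies in a block numbered at least $j+1\ge i+2$. In particular, $x_{r+1}\in X_j^+$, so
\begin{equation}\label{eq:back}
\Pr\nolimits_{x_r}[\tau_A<\tau_{x_{r+1}}]>\gamma.
\end{equation}
By Proposition \ref{prop:blocks}, $H(x_{r+1},x_r)\ge\Delta$. The index of $x_r$ on the track is at least $b$, so $H(y,x_r)\le3M$ for all $y\in A$. It follows that $x_{r+1}\notin A$. By (\ref{eq:markov}), it also follows that
\begin{equation}\label{eq:order}
\Pr\nolimits_y[\tau_{x_{r+1}}<\tau_{x_r}]\le3M/\Delta=\gamma/8\qquad\text{for all }y\in A.
\end{equation}

For $x\notin A$, a \emph{passage to $x$} is a visit to $x$ such that the preceding visit to $A\cup\{x\}$ was in $A$. Let $\omega(x)\le1$ be the long-run number of passages to $x$ per step, which exists by the ergodic theorem. Every round trip between $x$ and a fixed state of $A$ contains a passage, so $\omega(x)\ge1/(2W)$.

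Now fix $2\le r<L$. Consider the stretches of the walk that start at the first visit to $A$ after a passage to $x_{r+1}$ and end at the next visit to $x_{r+1}$. They are disjoint and occur with frequency $\omega(x_{r+1})$. Condition on the walk up to the start of one stretch. By (\ref{eq:order}), the stretch contains a passage to $x_r$ with probability at least $1-\gamma/8$. Given this, (\ref{eq:back}) and (\ref{eq:order}) show that it contains a second one with probability at least $\gamma(1-\gamma/8)$. The number of passages to $x_r$ in the stretch, capped at two, therefore has conditional expectation at least
$$(1-\gamma/8)\bigl(1+\gamma(1-\gamma/8)\bigr)\ge1+\gamma/2.$$
By the law of large numbers for bounded martingale differences, $\omega(x_r)\ge(1+\gamma/2)\,\omega(x_{r+1})$. Hence $(1+\gamma/2)^{L-2}\le2W$, which gives the desired bound on $L$.
\end{proof}

\begin{proposition}\label{prop:windows}
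Given the levels, one can find windows for all hops in $\Ot(\vol(U)/\gamma)$ time with high probability. Their total volume is $\Ot(\vol(U)/\gamma)$.
\end{proposition}

\begin{proof}
Sort $U$ by level once. For a hop $(i,j)$, consider $A_{a_j}$ in order of decreasing level. For $e=0,1,2,\ldots$, let $R$ be the longest prefix with volume at most $2^e$, with the states of $X_j^+$ removed. Use Lemma \ref{lem:solve} to compute $\nu_x^R(A_{a_j}\setminus X_j^+)$ up to error $\gamma/2$ for all $x$ in block $i$. Stop when all computed values are at most $3\gamma/2$. At that point $R$ is a window.

The levels that the hop needs form an interval $(b,a_j]$. Let $D$ be the volume of the states with these levels. Once $2^e\ge D$, a walk that exits $R$ into $A_{a_j}\setminus X_j^+$ enters $A_b$ before $X_j^+$, where $A_0:=\emptyset$. Since $b$ is not needed, this has probability at most $\gamma$, and the search stops. The hop needs the level of every state in block $i$, so that block has size at most $D$. The search thus takes $\Ot(D)$ time and returns a window of volume at most $2D$. Proposition \ref{prop:need} bounds the sum of $D$ over all hops.
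\end{proof}

\subsection{Jumps}

A \emph{jump} consists of a region $R$, a set $F$ of far exits, and a set $Z$ of landing states. The last two may depend on the index $t$ of the target. We use two kinds:
\begin{itemize}
\item (Entry) This jump starts from any $x\in U\setminus X$ and applies to all $t$. It has
$$R=U\setminus X,\qquad F=V\setminus A_t,\qquad Z=X\cap A_t.$$
\item (Hop $(i,j)$) This jump starts from any $x$ in block $i$ and applies to all $t\ge a_j$. Its region $R$ is the window of the hop, and
$$F=V\setminus A_{a_j},\qquad Z=X_j^+\cap A_{a_j}.$$
\end{itemize}
In both cases $v_t\notin R$ and $Z\subseteq X\cap A_t$. For a hop, $Z$ is contained in block $j$. Indeed, every $y\in Z$ has $H(y,v_{a_j})\le3M<\Delta$, so Proposition \ref{prop:blocks} excludes all later blocks.

For each jump, the functions $f_t:=g_t\one_F$ are nonincreasing in $t$. We apply Lemma \ref{lem:mono} to them with parameters $\delta$ and $\min(\beta,1)$, and we compute $T_R$ up to error $\beta$. Define the \emph{reward} $\rew(x,t)$ to be the sum of the resulting estimates of $T_R(x)$ and $\nu_x^R[f_t]$. We also apply Lemma \ref{lem:sparse} with parameter $\gamma$ to obtain $\nuh_x$.

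\begin{proposition}\label{prop:jump}
Let $\theta':=\theta+5\delta$. With high probability, the following holds for every jump, every starting state $x$, and every applicable $t$. The quantity $d(x,t):=H_t(x)-\nuh_x[H_t\one_Z]$ satisfies
$$(1-\theta')\,d(x,t)-O(\beta)\le\rew(x,t)\le(1+\theta')\,d(x,t)+O(\beta),$$
where the hidden constants are absolute.
\end{proposition}

\begin{proof}
Write $\nu=\nu_x^R$, and let $d':=T_R(x)+\nu[H_t\one_F]$.

We first compare $d'$ with $d(x,t)$. For the entry jump, every exit lies in $F$ or $Z$. For a hop, all other exits lie in $A_{a_j}\setminus X_j^+$. They have total probability at most $2\gamma$, and $H_t\le3M$ on them. By (\ref{eq:exit}),
$$|H_t(x)-d'-\nu[H_t\one_Z]|\le6\gamma M.$$
The function $H_t\one_Z$ takes values in $[0,3M]$ and does not depend on the randomness of Lemma \ref{lem:sparse}. Replacing $\nu$ with $\nuh_x$ therefore changes its expectation by at most $3\gamma M$. Hence $|d(x,t)-d'|\le9\beta$.

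Next, we show that
\begin{equation}\label{eq:far}
|\nu[f_t]-\nu[H_t\one_F]|\le(\theta+3\delta)\,\nu[H_t\one_F]+3\beta.
\end{equation}
Exits outside $A_t$ are handled by Proposition \ref{prop:levels}(c). The other exits in $F$ occur only for a hop, and they lie in $A_t\setminus A_{a_j}\subseteq U\setminus A_{a_j}$. They have $H_{a_j}\ge M$ by Proposition \ref{prop:levels}(b). A walk that exits at one of them has not yet visited $v_{a_j}$, and $H_{a_j}(x)\le\mu$. By (\ref{eq:markov}), their total probability is at most $\mu/M$. By (\ref{eq:g}), each has error at most $\theta H_t+3\mu$. Since $\mu^2/M=\beta$, this proves (\ref{eq:far}).

Lemma \ref{lem:mono} adds relative error $\delta$ and additive error $\beta$. Since $(1+\delta)(1+\theta+3\delta)\le1+\theta'$, we get $|\rew(x,t)-d'|\le\theta'd'+O(\beta)$. Combining this with $|d(x,t)-d'|\le9\beta$ completes the proof.
\end{proof}

\subsection{The query and proof of Lemma \ref{lem:refine}}

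The record of a state contains its level and, if it lies on the track, its index and block. For each jump that can start at the state, it also contains the data that define $\rew$ and $\nuh$. The query $(u,v_t)$ returns \textsf{far} if $u\notin A_t$. Otherwise, it returns the average of $\Theta(\lambda^3K^2\Lambda^2)$ independent runs of the procedure below. We draw the random numbers for these runs during preprocessing and store them with $v_1$, so that the answer is a fixed function of $u$ and $t$.

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{$\Trial(u,t)$}
\KwIn{An index $t$ with $v_t$ in block $j^*$, and a state $u\in A_t$}
$x\gets u$, \ $\Sigma\gets0$\;
\While{$x\notin X$, or $x$ lies in a block $i<j^*$}{
Use the entry jump if $x\notin X$, and otherwise the longest hop $(i,j)$ with $j\le j^*$\;
$\Sigma\gets\Sigma+\rew(x,t)$\;
Replace $x$ with a sample from $\nuh_x$\;
\lIf{$x\notin Z$}{\Return{$\Sigma$}}
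}
\Return{$\Sigma+H^0(x,v_t)$}\label{line:last}
\end{algorithm}

\begin{proof}[Proof of Lemma \ref{lem:refine}]
\textbf{Queries.} At most $O(\lambda)$ jumps can start at any one state, so each record has size $\poly(K)$. Each hop $(i,j)$ either ends the trial or lands in block $j$. A trial therefore makes $O(\lambda)$ jumps, and every jump after the first starts on the track.

\textbf{Approximation.} The claim about \textsf{far} is Proposition \ref{prop:levels}(c). Now let $u\in A_t$. Every state from which the trial continues lies in $A_t$, and so has $H_t\le3M$. On Line \ref{line:last}, $x$ lies in block $j^*$ or in a later block. In the first case, $C(x,v_t)\le4\Delta$ by Proposition \ref{prop:blocks}. In the second case, $C(x,v_t)\le3M+\mu\le4\Delta$. By (\ref{eq:near}), $H^0(x,v_t)$ is within $\beta$ of $H_t(x)$.

Consider an idealized trial that adds $d(x,t)$ in place of each reward and $H_t(x)$ on Line \ref{line:last}. We have $H_t(x)=d(x,t)+\nuh_x[H_t\one_Z]$ by definition. By induction on the number of remaining jumps, the idealized trial has expected value exactly $H_t(u)$. Summing Proposition \ref{prop:jump} along the trial and taking expectations gives
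$$|\E[\Trial(u,t)]-H_t(u)|\le\theta'H_t(u)+O(\lambda\beta)\le\theta'H_t(u)+\eta/4,$$
provided that $c_0$ is large enough. Each $d(x,t)$ on the trial has absolute value at most $3M$, so the output has absolute value $O(\lambda M)\le O(\lambda K\Lambda\eta)$. By Hoeffding's inequality, the average of the runs is within $\eta/4$ of its expectation with high probability. A union bound over $u$ and $t$ proves the guarantee.

\textbf{Runtime.} Finding the levels by binary search and finding the blocks take $\Ot(|U|)$ oracle calls. By Proposition \ref{prop:windows}, the regions of all jumps have total volume $\Ot(\vol(U)/\gamma)$ and can be found in that time. Lemmas \ref{lem:mono} and \ref{lem:sparse} spend $\poly(K)$ operations and oracle calls per unit of volume.
\end{proof}

\section{Subroutines for exit distributions}\label{sec:exit}

\subsection{Monotone families}

The algorithm for Lemma \ref{lem:mono} divides the range of $t$ recursively. Once the value at a state is nearly constant on an interval, we fix that value and treat the state as part of the boundary.

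\begin{proof}[Proof of Lemma \ref{lem:mono}]
Add $\beta/2$ to every $f_t$. It suffices to approximate the new expectations $F_t(u):=\nu_u^R[f_t]\in[\beta/2,2W]$ up to relative error $\delta$. Let $\sigma:=\delta/(10(\lambda+1))$.

We recurse on a balanced binary tree of intervals of $\{1,\ldots,N\}$, which has depth at most $\lambda$. A node $J=[a,b]$ receives a set $S\subseteq R$ of \emph{active} states, with $S=R$ at the root. Each $x\in R\setminus S$ has been \emph{frozen} with a value $c(x)$ at an ancestor of $J$. For $t\in J$ and $u\in S$, let $F_t^J(u)$ be the expectation under $\nu_u^S$ of the function that equals $f_t$ outside $R$ and equals $c$ on $R\setminus S$. This is nonincreasing in $t$.

The node computes $F_a^J$ and $F_b^J$ on $S$ up to a factor of $e^{\pm\sigma/8}$. If their computed ratio at $u$ is at most $e^\sigma$, it freezes $u$ with the computed value of $F_a^J(u)$. If any states remain active, it passes them to both children. At a leaf $a=b$, so all states are frozen. The list of $u$ consists of the nodes at which $u$ was frozen, with the corresponding values. The estimate for $t$ is the value at the listed node that contains $t$.

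\textbf{Approximation.} A value frozen at $J$ is within a factor of $e^{\pm2\sigma}$ of $F_t^J(u)$ for all $t\in J$. By the strong Markov property, $F_t(u)=\nu_u^S[F_t]$, where $F_t=f_t$ outside $R$. Induction shows that at depth $h$, $F_t^J$ is within a factor of $e^{\pm2\sigma h}$ of $F_t$. All values are therefore within a factor of $e^{\pm\delta/5}$ of the truth. In particular, they are at least $\beta/4$, so the accuracy of Lemma \ref{lem:solve} suffices.

\textbf{Runtime.} Suppose that $u$ remains active after $J$. Then $F_a^J(u)\ge e^{3\sigma/4}F_b^J(u)$. The frozen values cancel in the difference $F_a^J-F_b^J$, and $F_a\ge F_b$ everywhere. Hence
$$F_a(u)-F_b(u)=\nu_u^S[F_a-F_b]\ge F_a^J(u)-F_b^J(u)\ge\tfrac34\sigma F_b^J(u)\ge\tfrac12\sigma F_b(u).$$
Since $F_t(u)$ is monotone and lies in $[\beta/2,2W]$, this happens for $O(\lambda/\sigma)$ nodes at each depth. Each state is thus active at $O(\lambda^2/\sigma)$ nodes. A node takes $\Ot(\vol(S))$ operations and function evaluations, including the time to look up frozen values at its ancestors.
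\end{proof}

\subsection{Sparse exit distributions}

We combine precision sampling \cite{AKO11} with the Count-Min sketch \cite{CM05}. Both are linear, so each coordinate of the sketch can be computed for all starting states with one call to the solver.

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
Let $\partial$ be the set of out-neighbors of $R$ outside $R$, and let $s:=\Theta(\lambda/\gamma^2)$. Draw independent uniform $\chi_{x,i}\in(0,1]$ for $x\in\partial$ and $1\le i\le s$. With high probability, they are all at least $W^{-O(1)}$. Fix $u\in R$, and let $y(x,i):=\nu_u^R(x)/\chi_{x,i}$.

\textbf{Sampling.} Let $\phi(y):=\min(1,\max(0,y-1))$. For $p\in[0,1]$ and uniform $\chi$,
$$\E\,\phi(p/\chi)=p\int_1^\infty\frac{\phi(y)}{y^2}\,dy=p\ln2.$$
Define the measure $\nu'(x):=(s\ln2)^{-1}\sum_i\phi(y(x,i))$. Then $\nu'[f]$ has mean $\nu_u^R[f]\le1$ and is a sum of independent terms in $[0,1/(s\ln2)]$. By Bernstein's inequality, it is within $\gamma/10$ of its mean with high probability. Similarly, $\E\min(1,p/\chi)=p(1+\ln(1/p))$, so $\sum_{x,i}\min(1,y(x,i))$ has mean at most $s(1+\ln n)$. With high probability, this sum is at most $T:=4s\lambda$.

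\textbf{Recovery.} Let $\alpha:=\gamma/(250\lambda)$. Order the pairs $(x,i)$, and for a dyadic interval $J$ of pairs let $y(J)$ be the sum of its entries. At each dyadic level, $\sum_J\min(1,y(J))\le T$. For each level, use $\Theta(\lambda)$ independent random maps to hash the intervals into $\lceil2T/\alpha\rceil$ buckets. By Markov's inequality applied to the capped sums, the other intervals in the bucket of $J$ contribute less than $\alpha$ with probability at least $1/2$. The smallest of the bucket sums containing $J$ is therefore within $\alpha$ of $y(J)$ with high probability.

Each bucket sum equals $\nu_u^R[h]$ for a function $h\le W^{O(1)}$ that does not depend on $u$. Lemma \ref{lem:solve} computes it for all $u$ up to error $\alpha$, so we can estimate any $y(J)$ up to error $2\alpha$. For each $u$, descend the dyadic tree through the intervals whose estimates are at least $3/4$. These intervals have $y(J)\ge1/2$, so there are at most $2T$ of them per level. The descent finds every entry with $y(x,i)\ge1$.

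Since $\phi$ is $1$-Lipschitz, the estimates of the entries that were found define a measure $\nu''$ with at most $2T$ atoms and
$$\|\nu''-\nu'\|_1\le\frac{4T\alpha}{s\ln2}\le\frac{\gamma}{10}.$$
Thus $|\nu''[f]-\nu_u^R[f]|\le\gamma/5$, and the same holds for the constant function $1$. Normalizing $\nu''$ gives $\nuh_u$.

\textbf{Runtime.} There are $\poly(\lambda/\gamma)$ buckets, each of which requires one solve. The descent takes $\poly(\lambda/\gamma)$ time for each $u$.
\end{proof}

\section{Approximation relative to commute times}

We now prove Lemma \ref{lem:near}. We write $H(u,v)$ as a sum of inner products, one for each time scale, such that the product of the norms at every scale is at most $C(u,v)$.

Let $\Pi:=\mathrm{diag}(\pi)$ and $\langle a,b\rangle_\pi:=\sum_y\pi_ya(y)b(y)$. For $s>0$, let $G_s:=((1+s)I-P)^{-1}\Pi^{-1}$. If $\zeta$ is a geometric time with $\Pr[\zeta\ge i]=(1+s)^{-i}$, independent of the walk, then
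$$\Pr\nolimits_x[\xi_\zeta=y]=s\pi_yG_s(x,y).$$
Since $\zeta$ is memoryless,
\begin{equation}\label{eq:green}
G_s(x,v)=\Pr\nolimits_x[\tau_v\le\zeta]\,G_s(v,v),\qquad G_s(v,v)=\frac1{(1+s)\pi_v\Pr_v[\zeta<\tau_v^+]}.
\end{equation}
For $u\ne v$, define
$$D_s(u,v):=G_s(v,v)-G_s(u,v),\qquad r_s:=G_s(v,\cdot)-G_s(u,\cdot),\qquad c_s:=G_{2s}(\cdot,v).$$
The resolvent identity $G_s-G_{2s}=sG_s\Pi G_{2s}$ gives
\begin{equation}\label{eq:tele}
D_s(u,v)-D_{2s}(u,v)=s\langle r_s,c_s\rangle_\pi.
\end{equation}

\begin{proposition}\label{prop:norms}
For all $s>0$ and $u\ne v$, we have $s\|r_s\|_\pi\|c_s\|_\pi\le C(u,v)$.
\end{proposition}

\begin{proof}
Write $C=C(u,v)$ and $p=\Pr_u[\zeta<\tau_v]$, so that $D_s(u,v)=pG_s(v,v)$. An excursion from $v$ that visits $u$ ends with a walk from $u$ to $v$. Hence $\Pr_v[\zeta<\tau_v^+]\ge p\Pr_v[\tau_u<\tau_v^+]$. By (\ref{eq:green}) and (\ref{eq:kac}),
$$0\le D_s(u,v)=pG_s(v,v)\le C.$$
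The same bound holds for $D_s(v,u)$.

For $y\notin\{u,v\}$, we have $(1+s)\pi_yr_s(y)=\sum_x\pi_xP(x,y)r_s(x)$. The weights on the right sum to $\pi_y$, so $|r_s|$ attains its maximum at $u$ or $v$. Since $r_s(v)=D_s(u,v)$ and $r_s(u)=-D_s(v,u)$, we get $\|r_s\|_\infty\le C$. Furthermore, given $\tau_v\le\zeta$, the state $\xi_\zeta$ has the same distribution from $u$ as it has from $v$. Hence $\sum_y\pi_y|r_s(y)|\le2p/s$, and $\|r_s\|_\pi^2\le2pC/s$.

Finally, $0\le c_s\le G_{2s}(v,v)\le G_s(v,v)$ and $\sum_y\pi_yc_s(y)=1/(2s)$. Thus $\|c_s\|_\pi^2\le G_s(v,v)/(2s)$. Multiplying the two bounds gives $s^2\|r_s\|_\pi^2\|c_s\|_\pi^2\le C\cdot pG_s(v,v)\le C^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:near}]
Return $0$ if $u=v$. Otherwise $C(u,v)\ge2$.

\textbf{Truncation.} For large $s$, we use $D_s(u,v)\le1/(s\pi_v)\le W/s$. For small $s$, note that $s\tau-(s\tau)^2\le1-(1+s)^{-\tau}\le s\tau$ for integers $\tau\ge0$. Hitting and return times have second moment $O(W^2)$, since the walk hits $v$ in any $\lceil2W\rceil$ steps with probability at least $1/2$. By (\ref{eq:green}) and (\ref{eq:kac}), for $s$ at most a small constant times $W^{-2}$,
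$$D_s(u,v)=\frac{\E_u[1-(1+s)^{-\tau_v}]}{(1+s)\pi_v\E_v[1-(1+s)^{-\tau_v^+}]}=H(u,v)+O(sW^3).$$
Sum (\ref{eq:tele}) over the $O(\lambda)$ powers of two between $\Theta(\gamma/W^3)$ and $\Theta(W/\gamma)$. With suitable constants, the result is within $\gamma/2$ of $H(u,v)$.

\textbf{Sketching.} Take $Q$ from Lemma \ref{lem:jl} with accuracy $\Theta(\gamma/\lambda)$. For every scale $s$ and state $x$, store $a_s(x):=Q\Pi^{1/2}G_s(x,\cdot)^T$ and $b_s(x):=Q\Pi^{1/2}G_{2s}(\cdot,x)$. Let
$$H^0(u,v):=\sum_ss\,\langle a_s(v)-a_s(u),\,b_s(v)\rangle.$$
By Proposition \ref{prop:norms}, the total sketching error is at most $\gamma C(u,v)/2$.

\textbf{Runtime.} One call to Lemma \ref{lem:solve} computes one coordinate of $a_s$ or $b_s$ for all states. All quantities involved are at most $W^{O(1)}$, and $\pi\ge1/W$. Computing $\pi$ and the solutions to accuracy $W^{-c}$, for a large constant $c$, therefore adds error at most $\gamma/2$. The total error is at most $\gamma+\gamma C(u,v)/2\le\gamma C(u,v)$.
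\end{proof}

\section{Smaller oracles and escape probabilities}

If all hitting times are known during preprocessing, we can find tracks with smaller overlap by using the exponential shifts of Miller, Peng, and Xu \cite{MPX13}.

\begin{proposition}\label{prop:mpx}
Given $H$ and $r>0$, one can partition $V$ into $O(\lambda r)$-tracks in polynomial time such that, with high probability, each set $\{v:H(u,v)\le r\}$ meets $O(\lambda^2)$ tracks.
\end{proposition}

\begin{proof}
Draw independent exponential shifts $\chi_z$ with mean $r$. With high probability, they are all $O(\lambda r)$. Let $\psi(v):=\min_z(H(z,v)-\chi_z)$, and attach $v$ to the minimizer $z$. Taking $z=v$ shows that $\psi(v)\le0$. Hence $|\psi(v)|$ and $H(z,v)$ are both $O(\lambda r)$. By Propositions \ref{prop:compare} and \ref{prop:sort}, the states attached to one $z$ can be arranged into an $O(\lambda r)$-track.

Call $z$ \emph{competitive} for $v$ if $H(z,v)-\chi_z\le\psi(v)+5r$. Fix $v$, and condition on the $j$th smallest of the values $H(z,v)-\chi_z$ and on which $z$ give smaller ones. By memorylessness, each of the smaller values is within $5r$ of it with probability at most $1-e^{-5}$, independently. So $v$ has at least $j$ competitive states with probability at most $(1-e^{-5})^{j-1}$. With high probability, every $v$ has $O(\lambda)$ competitive states.

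Now fix $u$. Split $\{v:H(u,v)\le r\}$ into $O(\lambda)$ classes, on each of which $\psi$ varies by at most $r$. By Propositions \ref{prop:compare} and \ref{prop:sort}, each class can be arranged into a $4r$-track. Let $v^*$ be its last state. If a state $v$ in the class is attached to $z$, then
$$H(z,v^*)-\chi_z\le\psi(v)+4r\le\psi(v^*)+5r.$$
Thus $z$ is competitive for $v^*$, and the class meets $O(\lambda)$ tracks of the partition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Compute $H$ exactly. For each $r\in\{1,2,4,\ldots,2^\lambda\}$, partition $V$ into $\mu$-tracks by Proposition \ref{prop:mpx}, where $r\le\mu=O(\lambda r)$. Run $\Refine$ on each track $X$ with the exact values as the oracle and with
$$U=V,\qquad\theta=0,\qquad\eta=\ep r/2,\qquad\delta=\ep/10,\qquad\Lambda=O(\lambda/\ep).$$
Keep only the records of the states in $\bigcup_{v\in X}\In(v,r)$, which include the states of $X$. Each state keeps $O(\lambda^2)$ records for each $r$. Together with one copy of $H^0$, the total size is $n\cdot\poly(\lambda/\ep)$.

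Given $u\ne v$, find the least $r$ for which the track of $v$ has kept a record of $u$ and the query does not return \textsf{far}. Return the result of that query. Every $r\ge H(u,v)$ satisfies both conditions, so the chosen $r$ is at most $2H(u,v)$. The error is at most $5\delta H(u,v)+\ep r/4\le\ep H(u,v)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:escape}]
Let $B:=2W^{c+1}$. Modify the chain so that at $o$ it stays put with probability $B/(B+1)$ and otherwise moves according to $P$. The new hitting times $H'$ are at most $W^{O(1)}$. Let $q:=\Pr_u[\tau_o<\tau_v]$, and let $N\ge1$ be the expected number of visits to $o$ before $\tau_v$ in the original chain started at $o$. Then
$$H'(u,v)=H(u,v)+BqN,\qquad H'(o,v)=H(o,v)+BN.$$
Hence
$$\left|\frac{H'(u,v)}{H'(o,v)}-q\right|=\frac{|H(u,v)-qH(o,v)|}{H(o,v)+BN}\le\frac WB=\frac{W^{-c}}2.$$
Two queries to an $(\ep/3)$-hitting time oracle for the modified chain estimate this ratio up to relative error $\ep$.
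\end{proof}

\begin{thebibliography}{CKK+18}

\bibitem[Ach03]{A03}
D.~Achlioptas.
\newblock Database-friendly random projections: Johnson--Lindenstrauss with binary coins.
\newblock {\em J. Comput. Syst. Sci.}, 66(4):671--687, 2003.

\bibitem[ACN08]{ACN08}
N.~Ailon, M.~Charikar, and A.~Newman.
\newblock Aggregating inconsistent information: ranking and clustering.
\newblock {\em J. ACM}, 55(5), 2008.

\bibitem[AF02]{AF02}
D.~Aldous and J.~A. Fill.
\newblock {\em Reversible Markov Chains and Random Walks on Graphs}.
\newblock Unfinished monograph, 2002.

\bibitem[AKO11]{AKO11}
A.~Andoni, R.~Krauthgamer, and K.~Onak.
\newblock Streaming algorithms via precision sampling.
\newblock In {\em FOCS}, 2011.

\bibitem[CKK+18]{CKK18}
M.~B. Cohen, J.~Kelner, R.~Kyng, J.~Peebles, R.~Peng, A.~B. Rao, and A.~Sidford.
\newblock Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations.
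\newblock In {\em FOCS}, 2018. arXiv:1811.10722.

\bibitem[CKP+16]{CKP16}
M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~Sidford, and A.~Vladu.
\newblock Faster algorithms for computing the stationary distribution, simulating random walks, and more.
\newblock In {\em FOCS}, 2016. arXiv:1608.03270.

\bibitem[CM05]{CM05}
G.~Cormode and S.~Muthukrishnan.
\newblock An improved data stream summary: the count-min sketch and its applications.
\newblock {\em J. Algorithms}, 55(1):58--75, 2005.

\bibitem[GNY25]{GNY25}
M.~Ghadiri, H.-A. Nguyen, and J.~Yang.
\newblock Entrywise approximation for matrix inversion and linear systems.
\newblock arXiv:2504.19054, 2025.

\bibitem[HSDT25]{HSDT25}
T.~Haris, F.~Spaeh, S.~Dragazis, and C.~Tsourakakis.
\newblock Estimating hitting times locally at scale.
\newblock In {\em NeurIPS}, 2025. arXiv:2511.04343.

\bibitem[JL84]{JL84}
W.~B. Johnson and J.~Lindenstrauss.
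\newblock Extensions of Lipschitz mappings into a Hilbert space.
\newblock {\em Contemporary Mathematics}, 26:189--206, 1984.

\bibitem[KM09]{KM09}
J.~Kelner and A.~Madry.
\newblock Faster generation of random spanning trees.
\newblock In {\em FOCS}, 2009.

\bibitem[MPX13]{MPX13}
G.~L. Miller, R.~Peng, and S.~C. Xu.
\newblock Parallel graph decompositions using random shifts.
\newblock In {\em SPAA}, 2013.

\bibitem[PSYZ26]{PSYZ26}
R.~Peng, S.~Sachdeva, J.~Yang, and Y.~Zhao.
\newblock Fully dynamic random-walk quantities on undirected expanders and $\kappa$-uniform directed graphs.
\newblock arXiv:2610.17712, 2026.

\bibitem[SM07]{SM07}
P.~Sarkar and A.~Moore.
\newblock A tractable approach to finding closest truncated-commute-time neighbors in large graphs.
\newblock In {\em UAI}, 2007. arXiv:1206.5259.

\bibitem[SS08]{SS08}
D.~A. Spielman and N.~Srivastava.
\newblock Graph sparsification by effective resistances.
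\newblock In {\em STOC}, 2008.

\bibitem[SS10]{SS10}
M.~Saks and C.~Seshadhri.
\newblock Local monotonicity reconstruction.
\newblock {\em SIAM J. Comput.}, 39(7):2897--2926, 2010.

\bibitem[TZ01]{TZ01}
M.~Thorup and U.~Zwick.
\newblock Compact routing schemes.
\newblock In {\em SPAA}, 2001.

\bibitem[VSK+22]{VSK22}
A.~Velingker, A.~K. Sinop, I.~Ktena, P.~Veli\v{c}kovi\'c, and S.~Gollapudi.
\newblock Affinity-aware graph networks.
\newblock arXiv:2206.11941, 2022.

\bibitem[ZCD+13]{ZCD13}
X.~Zhao, A.~Chang, A.~Das~Sarma, H.~Zheng, and B.~Y. Zhao.
\newblock On the embeddability of random walk distances.
\newblock {\em Proc. VLDB Endowment}, 6, 2013.

\bibitem[ZXZ20]{ZXZ20}
Z.~Zhang, W.~Xu, and Z.~Zhang.
\newblock Nearly linear time algorithm for mean hitting times of random walks on a graph.
\newblock In {\em WSDM}, pages 726--734, 2020.

\end{thebibliography}

\end{document}
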